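\documentclass[reqno,11pt]{amsart}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}
\crefname{equation}{}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ang}[1]{\left\langle #1 \right\rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\intercal}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\tP}{\widetilde{P}}

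\title{The fixed-angle problem for two-distance sets is uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jiang, Tidor, Yao, Zhang, and Zhao determined the maximum number of equiangular lines with a fixed angle in high dimensions, and they posed the same problem for spherical two-distance sets. We prove that this problem has no effective solution.

For $-1<\beta<0<\alpha<1$, let $N_{\alpha,\beta}(d)$ be the largest number of unit vectors in $\RR^d$ whose pairwise inner products lie in $\{\alpha,\beta\}$. This function grows linearly in $d$. We show that no algorithm, given algebraic $\alpha$ and $\beta$, can approximate its leading coefficient to a prescribed accuracy, and that no sound proof system can certify all true upper bounds on this coefficient.

The main new ingredient is an inverse theorem for signed graphs: the multiplicity of a single eigenvalue can force an arbitrary finite system of local rules on permutations.
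\end{abstract}

\maketitle

\section{Introduction}

A \emph{spherical two-distance set} is a set of unit vectors with only two inner products between distinct vectors. Such sets have been studied since the work of Delsarte, Goethals, and Seidel~\cite{DGS77}. We write $N_{\alpha,\beta}(d)$ for the largest size of such a set in $\RR^d$ with inner products $\alpha$ and $\beta$. When $\beta<0\le\alpha$ are fixed, $N_{\alpha,\beta}(d)$ is linear in $d$ by a theorem of Bukh~\cite{Bukh16}, and the problem is to find the constant.

The case $\beta=-\alpha$ is the equiangular lines problem of Lemmens and Seidel~\cite{LS73}. After advances in \cite{Bukh16,BDKS18,JP20}, it was solved by Jiang, Tidor, Yao, Zhang, and Zhao~\cite{JTYZZ21}; see \cite{BB24} for better ranges of $d$. They proved that $N_{\alpha,-\alpha}(d)/d\to k/(k-1)$, where $k\le\infty$ is the least order of a graph with spectral radius $(1-\alpha)/(2\alpha)$. One can compute this limit to any accuracy by listing small graphs.

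Their paper ends by asking for $N_{\alpha,\beta}(d)$ in general \cite[Question 6.5]{JTYZZ21}, and the determination of $\lim N_{\alpha,\beta}(d)/d$ is the main problem of their sequel \cite[Problem 1.1]{JTYZZ23}. The sequel introduces the following parameter. Our sign convention is opposite to theirs.

\begin{definition}
A \emph{signed graph} is a symmetric $\{0,\pm1\}$-matrix $T$ with zero diagonal. It is \emph{$p$-colorable} if its vertices can be colored with $p$ colors so that $v$ and $w$ get the same color when $T_{vw}=-1$ and different colors when $T_{vw}=1$. Let $k_p(\lambda)$ be the infimum of the order of $T$ divided by the multiplicity of $-\lambda$, over all $p$-colorable $T$ with least eigenvalue $-\lambda$.
\end{definition}

Put $\lambda=(1-\alpha)/(\alpha-\beta)$ and $p=\lfloor-\alpha/\beta\rfloor+1$. It was conjectured in \cite{JTYZZ23} that $N_{\alpha,\beta}(d)/d\to k_p(\lambda)/(k_p(\lambda)-1)$, and this was proved there when $p\le2$ or $\lambda\in\{1,\sqrt2,\sqrt3\}$. Jiang and Polyanskii~\cite{JP21} extended it to all $\lambda<\lambda^*\approx2.0198$. The authors of \cite{JTYZZ23} also point out that they have no general way to estimate or certify $k_p(\lambda)$.

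We show that no general method exists, either for $k_p(\lambda)$ or for the geometric problem itself.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\alpha,\beta,\lambda$ range over real algebraic numbers with $-1<\beta<0<\alpha<1$ and $\lambda>0$.
\begin{enumerate}[(a)]
\item No algorithm, given $\alpha$, $\beta$ and a rational $\eps>0$, outputs a rational number $x$ with
\[
\liminf_{d\to\infty}\frac{N_{\alpha,\beta}(d)}{d}-\eps\le x\le\limsup_{d\to\infty}\frac{N_{\alpha,\beta}(d)}{d}+\eps.
\]
\item The set of triples $(\alpha,\beta,c)$ with $c\in\QQ$ and $\limsup_{d\to\infty}N_{\alpha,\beta}(d)/d<c$ is not recursively enumerable.
\item No algorithm, given $\lambda$, $p$ and a rational $\eps>0$, computes $1/k_p(\lambda)$ to within $\eps$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof uses only $10\le\lambda\le12$. It does not depend on the conjecture above or on the existence of the limit. By (b), every sound method whose certificates can be checked by a computer misses some true strict upper bound. This applies to semidefinite hierarchies and to forbidden subgraph arguments. It also applies to ZFC, provided that ZFC is arithmetically sound.
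\end{remark}

Undecidability is known for other extremal problems, such as inequalities between graph densities~\cite{HN11} and hypergraph Tur\'an problems~\cite{LL26}. In those problems the input is a finite list of combinatorial structures. Here the input consists of two angles, and most of the work goes into making a single number impose a combinatorial structure.

\section{Proof ideas}\label{sec:ideas}

This section describes the steps of the proof and their sources.

\smallskip
\emph{A hard problem about permutations.} A \emph{test} consists of a finite subset $\mathcal W$ of a finitely generated free group and a family $\mathcal D$ of subsets of $\mathcal W$. In an action of the free group on a finite set, a point $\omega$ \emph{passes} if $\{w\in\mathcal W:w\omega=\omega\}\in\mathcal D$. The test is \emph{satisfiable} if every point passes in some nonempty finite action. It is \emph{approximately satisfiable} if the proportion of passing points can be made arbitrarily close to $1$. We start from the theorem behind the disproof of the Aldous--Lyons conjecture.

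\begin{theorem}[Bowen, Chapman, Lubotzky, and Vidick~\cite{BCLV,BCV}]\label{thm:BCLV}
There is an algorithm that turns a Turing machine into a test. The test is satisfiable if the machine halts, and it is not approximately satisfiable otherwise.
\end{theorem}

The subgroup tests of \cite{BCLV} are probability distributions on finitely many tests in our sense. The form above is obtained by taking the conjunction of these tests.

\smallskip
\emph{Reduction to signed graphs.} By the structure theorem of \cite{JTYZZ23}, a large two-distance set gives a $p$-colorable signed graph of bounded degree in which $-\lambda$ has high multiplicity. This graph may have up to $p$ eigenvalues below $-\lambda$. Our main technical result allows for them.

\begin{theorem}\label{thm:reduction}
There is an algorithm that, given a test and a positive integer $i$, outputs an algebraic number $\lambda\in[10,12]$ and integers $p,\kappa\ge2$ with the following properties.
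\begin{enumerate}[(a)]
\item If the test is satisfiable, then $k_p(\lambda)\le\kappa$ for every $i$.
\item Suppose that for every $i$ there is a sequence of $p$-colorable signed graphs of bounded degree and order $n\to\infty$, each with at most $p$ eigenvalues below $-\lambda$, in which $-\lambda$ has multiplicity at least $(1/\kappa-o(1))n$. Then the test is approximately satisfiable.
\end{enumerate}
\end{theorem}

\emph{Involutions and integer matrices.} In \cref{sec:involutions} we rewrite a test as a system of commuting involutions. One step adapts Mermin's magic square~\cite{Mer90}, whose use for encoding group relations we learned from Slofstra~\cite{Slo19}. A solution on $m$ points gives an orthonormal basis in which $B\otimes I_m$ is a signed graph, for a certain real matrix $B$. The point is that $B$ does not depend on the solution. Two-lifts, as in \cite{BL06}, are used to force two involutions to differ.

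\smallskip
\emph{One eigenvalue determines almost all of them.} In \cref{sec:construct} we perturb $B$ so that nearly all of its eigenvalues are Galois conjugates of the least one. For this we use the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier~\cite{DZ07}. Since conjugate eigenvalues have equal multiplicities, a graph as in (b) has nearly the same spectrum as our construction.

\smallskip
\emph{Cliques as markers.} The spectrum of a graph usually says little about its structure. We therefore build $B$ from large cliques with pendant paths, which Koval and Kwan~\cite{KK24} also use to make graphs recognizable from their spectra. Hoffman's structure theory~\cite{Hof73} locates the cliques in any competing graph. Each clique produces a large eigenvalue, and the perturbation series of this eigenvalue records how the cliques are linked. We take clique sizes in nearly algebraically independent ratios, so that the terms of the series can be read off one at a time. This is done in \cref{sec:inverse}.

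\section{Proof of the main theorem}

We deduce \cref{thm:main} from \cref{thm:BCLV,thm:reduction} and the following two results of \cite{JTYZZ23}. Fix $-1\le\beta<0\le\alpha<1$, and let $\lambda$ and $p$ be as in the introduction.
\begin{itemize}
\item \cite[Proposition 2.2]{JTYZZ23}: If $k_p(\lambda)<\infty$, then $\liminf N_{\alpha,\beta}(d)/d\ge k_p(\lambda)/(k_p(\lambda)-1)$.
\item \cite[Theorem 1.7]{JTYZZ23}: There is a $\Delta=\Delta(\alpha,\beta)$ with the following property. Given unit vectors with inner products $\alpha$ and $\beta$, let $G$ be the graph of pairs with inner product $\beta$. After at most $\Delta$ vectors are removed, $G$ differs from a complete $p$-partite graph $K$ by a graph of maximum degree at most $\Delta$.
\end{itemize}

\begin{proof}[Proof of \cref{thm:main}]
Given a Turing machine and an integer $i$, compute $\lambda,p,\kappa$ by \cref{thm:BCLV,thm:reduction}. Set
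\[
\mu=1-\frac1p,\qquad \alpha=\frac{\mu}{\lambda+\mu},\qquad \beta=\frac{\mu-1}{\lambda+\mu},\qquad c=\frac{\kappa}{\kappa-1}.
\]
Then $(1-\alpha)/(\alpha-\beta)=\lambda$ and $-\alpha/\beta=p-1$. If the machine halts, then for every $i$ we have $k_p(\lambda)\le\kappa$, and so $\liminf N_{\alpha,\beta}(d)/d\ge c$.

Suppose that $\limsup N_{\alpha,\beta}(d)/d\ge c$. By the structure theorem, for infinitely many $d$ there is a two-distance set of $n\ge(c-o(1))d$ vectors in $\RR^d$ for which $T=A_K-A_G$ is a $p$-colorable signed graph of bounded degree. Here $A_K$ and $A_G$ are the adjacency matrices. The Gram matrix, divided by $\alpha-\beta$, equals
\[
(\lambda I+T)+(\mu J-A_K),
\]
where $J$ is the all-ones matrix. This sum is positive semidefinite of rank at most $d$, and its second term has rank at most $p$. Hence $T$ has at most $p$ eigenvalues below $-\lambda$, and $-\lambda$ has multiplicity at least $n-d-p\ge(1/\kappa-o(1))n$.

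By \cref{thm:reduction}(b), it follows that if the machine does not halt, then $\limsup N_{\alpha,\beta}(d)/d<c$ for some $i$. For this $i$ we also have $k_p(\lambda)>\kappa$. So if any part of \cref{thm:main} were false, a search over all $i$ and all $\eps$ would enumerate exactly the machines that do not halt. This is impossible.
\end{proof}

\section{From tests to involutions}\label{sec:involutions}

\begin{definition}
An \emph{involution system} consists of a finite set of \emph{symbols}, a family of nonempty sets of symbols called \emph{blocks}, and a set of pairs of symbols called \emph{conflicts}. Each conflict must lie in a block.

A \emph{solution} assigns to each symbol a fixed-point-free involution of a nonempty finite set $X$. For each block, $X$ must have a partition into $4$-sets that are invariant under all symbols of the block. For each conflict $\{g,h\}$, we must have $gx\ne hx$ for all $x$.

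An \emph{approximate solution} is a sequence of sets $X$ with $\abs X\to\infty$, with a permutation for each symbol, in which all but $o(\abs X)$ points $x$ satisfy the following: $g^2x=x\ne gx$ for each symbol, $x$ lies in an invariant $4$-set for each block, and $gx\ne hx$ for each conflict.
\end{definition}

\begin{proposition}\label{prop:system}
From a test one can compute an involution system with the following properties. If the test is satisfiable, then the system has a solution. If the system has an approximate solution, then the test is approximately satisfiable.
\end{proposition}

\begin{proof}
We add constraints in three steps. For each one we say what it forces and how it is met in the intended solution. Every deduction about a point uses the constraints at boundedly many of its images. In an approximate solution it therefore holds at almost all points, and maps that are almost bijections can be corrected to bijections. So we argue as if the solution were exact.

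A $4$-set has exactly three fixed-point-free involutions, and they commute. Hence symbols in a common block commute. A \emph{triple} is a block $\{g,h,k\}$ in which all pairs are conflicts. It forces $ghk=1$, and it is satisfied by any three fixed-point-free involutions with product $1$.

\smallskip
\emph{Step 1: moves and bits.} Take a triple $\{a_1,a_2,a_3\}$. It generates a Klein four-group $V$ acting freely. Let $\bar X=X/V$. In the intended solution $X=\bar X\times V$.

A \emph{move} consists of symbols $s_1,s_2,s_3$ together with the triples $\{s_i,s_j,a_k\}$ for $\{i,j,k\}=\{1,2,3\}$. These symbols commute with $V$ and induce the same permutation $s$ of $\bar X$, with $s^2=1$. Conversely, every such $s$ arises by taking $s_i=s\times a_i$.

Next, put some further symbols into one block with $a_1,a_2,a_3$. Each of them agrees with some $a_i$ on each $V$-orbit, so it is a function $\bar X\to\{1,2,3\}$. Conflicts inside this block say that at each point of $\bar X$ these functions properly $3$-color a graph of our choice. A \emph{bit} is such a symbol in conflict with $a_3$. We give it the value $1$ where it equals $a_1$ and the value $0$ where it equals $a_2$.

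We can now impose the following constraints on $\bar X$.
\begin{enumerate}[(C1)]
\item \emph{Any Boolean relation among the values of bits at a point.} Use the standard reduction from satisfiability to $3$-coloring.
\item \emph{The relation $s''=ss'$ among moves.} Use the triple $\{s_1,s'_2,s''_3\}$. In particular we can make two moves commute.
\item \emph{A move $s$ has no fixed point.} Make $\{s_1,a_1\}$ a block and a conflict. This suffices because $s_1$ is already in conflict with $a_2$ and $a_3$.
\item \emph{A bit $b$ is invariant under $s$, and $s=s'$ wherever $b=1$.}
\end{enumerate}
For (C4), take a new symbol $y$, the blocks $\{b,s_3\}$, $\{y,s_3,a_1\}$, $\{y,s'_3,a_1\}$, $\{y,b\}$, and the conflict $\{y,b\}$. The first block gives the invariance. Where $b=1$ we have $yx\ne a_1x$, so $yx$ lies in both $\{s_3x,a_1s_3x\}$ and $\{s'_3x,a_1s'_3x\}$. Hence $s=s'$ there. In the intended solution, $y=s_3$ where $b=1$ and $y=a_1$ where $b=0$. Taking $s'=s$ imposes the invariance alone.

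\smallskip
\emph{Step 2: forcing a move $s$ to flip a bit $b$.} Introduce a fixed-point-free move $z$, a move $z'$ and a bit $c$. Require $s,z,z'$ to commute and $b$ to be $z$-invariant. Using (C1), (C2) and (C4), define moves
\[
u=sz^{c},\qquad u'=z'z^{b},\qquad u''=sz'z^{b+c+1},
\]
where each exponent is evaluated at the point to which the move is applied. Require $u''=u'u$. Since $u'ux=sz'z^{b(sx)+c(x)}x$ and $z$ has no fixed point, this says exactly that $b(sx)\ne b(x)$.

In the intended solution $\bar X$ has two auxiliary binary coordinates, which the moves and bits of Step 3 ignore. The move $z$ flips the first, the move $z'$ flips the second, and $c$ is the value of the second. Each of $u,u',u''$ is then an involution that preserves its exponent modulo $2$, as (C4) requires.

\smallskip
\emph{Step 3: the test.} We may enlarge $\mathcal W$ to the set of all words up to some positive length. Take bits $b,b'$, which divide $\bar X$ into four sheets $\bar X_{00},\bar X_{10},\bar X_{01},\bar X_{11}$. For $v,w\in\mathcal W$ take moves $s_{v,w}$ and $t_{v,w}$. Require that $s_{v,w}$ flips $b$, preserves $b'$, equals $s_{v,v}$ where $b'=0$, and equals $s_{w,w}$ where $b'=1$. Require the same of $t_{v,w}$ with $b$ and $b'$ exchanged. Finally, require $s_{v,w}$ and $t_{v',w'}$ to commute whenever $wv'=w'v$ in the free group.

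The commuting moves $s_{1,1}$ and $t_{1,1}$ identify all four sheets with $\Omega=\bar X_{00}$. Thus $s_{w,w}$ gives permutations $\sigma_w\colon\bar X_{00}\to\bar X_{10}$ and $\sigma'_w\colon\bar X_{01}\to\bar X_{11}$ of $\Omega$. Similarly $t_{w,w}$ gives $\tau_w\colon\bar X_{00}\to\bar X_{01}$ and $\tau'_w\colon\bar X_{10}\to\bar X_{11}$. The commutation relations read $\sigma'_w\tau_{v'}=\tau'_{w'}\sigma_v$. Taking two of the four words to be $1$ gives $\sigma_w=\sigma'_w=\tau_w=\tau'_w$. Taking $w'=1$ then shows that $w\mapsto\sigma_w$ is the restriction to $\mathcal W$ of an action of the free group. Conversely, every action on a set $\Omega$ defines such moves on $\bar X=\Omega\times\{0,1\}^4$.

It remains to detect fixed points. Take bits $e_w$ with $\{w:e_w=1\}\in\mathcal D$ everywhere. By (C4), require $s_{1,1}=s_{w,w}$ where $e_w=1$. Also take a pair of bits $c_w$ invariant under $s_{w,w}$ and a pair of bits $c'_w$ invariant under $s_{1,1}$. Require $c_w=c'_w$ where $b=1$, and $c_w\ne c'_w$ where $b=e_w=0$. On $\Omega$ these conditions force $e_w(\omega)=1$ if and only if $\sigma_w\omega=\omega$, so every point passes.

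For the intended solution, let $e_w(\omega)$ indicate whether $w\omega=\omega$, and let $\xi$ be a proper $3$-coloring of the nontrivial cycles of $w$, extended arbitrarily to $\Omega$. Put $c'_w=\xi(\omega)$. Put $c_w=\xi(\omega)$ where $b=1$ and $c_w=\xi(w\omega)$ where $b=0$.
\end{proof}

\section{Constructing the eigenvalue}\label{sec:construct}

Fix a test and its involution system. In this section we define $\lambda,p,\kappa$ and prove \cref{thm:reduction}(a). Implicit constants may depend on the test, but on nothing else.

\subsection*{The template}
Let $\Gamma_0$ be the graph whose vertices are the symbols, the blocks, and one more vertex $0$. Each symbol is joined to $0$ and to the blocks that contain it. The \emph{marked paths} of $\Gamma_0$ are the paths $g,0,h$ for conflicts $\{g,h\}$, and the paths $0,g,R$ for symbols $g$ in blocks $R$.

We define a larger graph $\Gamma$, whose vertices we call \emph{types}. Each type $u$ has a dimension $d_u\in\{1,8\}$, and it is \emph{scalar} if $d_u=1$. Each edge $uv$ has a $d_u\times d_v$ weight matrix $P_{uv}=P_{vu}^\T$.
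\begin{itemize}
\item Take four copies of $\Gamma_0$, with scalar types and all weights $\sqrt2$. Write $a^{(i)}$ for the $i$-th copy of a vertex $a$.
\item For each marked path $a,b,c$, add a \emph{gadget} with types $E,F$ of dimension $8$ and scalar types $e_1,\dots,e_8,f_1,\dots,f_8$. Its edges have weights
\[
P_{EF}=2I_4\oplus J_4,\qquad P_{e_iE}=P_{f_iF}=\sqrt2\,\be_i^\T,
\]
where $\be_i$ is a standard basis vector. For $i\le4$, join $e_i$ to $a^{(i)}$ and $f_i$ to $c^{(i)}$ with weight $1$.
\item Join $0^{(1)}$ with weight $1$ to $0^{(2)},0^{(3)},0^{(4)}$ and to the type $e_5$ of every gadget.
\end{itemize}
The edges $e_iE$ and $f_iF$ with $i\ge5$ are called \emph{overlap edges}. All others are \emph{ordinary}.

\begin{lemma}\label{lem:realize}
Suppose that the system has a solution on $m$ points. Then there are orthogonal matrices $U_u$ of order $d_um$ such that $\tP_{uv}=U_u^\T(P_{uv}\otimes I_m)U_v$ has entries in $\{0,\pm1\}$ for every edge $uv$. Moreover:
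\begin{enumerate}[(i)]
\item In each gadget, the rows of $\tP_{e_5E},\dots,\tP_{e_8E}$ are the indicator vectors of a partition into pairs. The same holds for $F$.
\item For each ordinary edge, either $\tP_{uv}$ is nonnegative, or its bipartite signed graph is a disjoint union of two-edge paths, or it is a disjoint union of $4$-cycles with an odd number of negative edges each.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the same matrices in all four copies of $\Gamma_0$. Let $U_0=I$. For a symbol $g$, let $U_g$ have the columns $(\be_x\pm\be_{gx})/\sqrt2$. For a block $R$, let $U_R$ have, on each $4$-set of its partition, the four columns
\[
\tfrac12(1,1,1,1),\quad\tfrac12(1,1,-1,-1),\quad\tfrac12(1,-1,1,-1),\quad\tfrac12(1,-1,-1,1).
\]
Each of these is fixed up to sign by every $g\in R$. So for each edge $ab$ of $\Gamma_0$, the matrix $\sqrt2\,U_a^\T U_b$ is a direct sum of $2\times2$ Hadamard matrices, up to permutations.

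For a marked path $a,b,c$, the matrix $2U_a^\T U_c$ is likewise a direct sum of $4\times4$ Hadamard matrices. Let $\Theta=I_4\otimes2U_a^\T U_c$. Its entrywise absolute value is $\abs\Theta=\Pi^\T(J_4\otimes I_m)\Pi'$ for some permutation matrices $\Pi,\Pi'$. Put
\[
U_E=\frac1{\sqrt2}\begin{pmatrix}I_4\otimes U_a&-I_4\otimes U_a\\ \Pi&\Pi\end{pmatrix},\qquad
U_F=\frac1{\sqrt2}\begin{pmatrix}I_4\otimes U_c&-I_4\otimes U_c\\ \Pi'&\Pi'\end{pmatrix}.
\]
Then
\[
\tP_{EF}=\frac12\begin{pmatrix}\abs\Theta+\Theta&\abs\Theta-\Theta\\ \abs\Theta-\Theta&\abs\Theta+\Theta\end{pmatrix}
\]
is a $\{0,1\}$-matrix. Take $U_{e_i}=U_a$ and $U_{f_i}=U_c$ for $i\le4$, and $U_{e_i}=U_{f_i}=I$ for $i\ge5$. The rows of $\tP_{e_iE}$ and $\tP_{f_iF}$ have the form $(\be,-\be)$ for $i\le4$ and $(\be,\be)$ for $i\ge5$, with $\be$ a standard basis vector. Every edge of weight $1$ gets the identity matrix.
\end{proof}

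\subsection*{The matrix $B$}
The integer $i$ in \cref{thm:reduction} encodes a positive integer $q_u$ for each type $u$. Put $L=100$. Each type $u$ receives the following \emph{sites}, some of which are called \emph{members}.
\begin{itemize}
\item There are $q_u$ paths of sites, called \emph{tails}. The first site of each tail is a member. The numbers $\ell$ of sites in the tails of all types are chosen so that $\ell>2L$ and the numbers $2\ell+1$ are distinct primes.
\item For each ordinary edge at $u$, there is a member joined to a further site, its \emph{connector}.
\item If $d_u=8$, there is one \emph{shared} member.
\item If $u=0^{(1)}$, there is a member joined to the center of a star with $100$ leaves.
\end{itemize}
Each site of type $u$ carries a copy of $\RR^{d_u}$.

Let $A$ be the symmetric block matrix with $I$ between joined sites and $P_{uv}$ between the two connectors of each ordinary edge $uv$. Its diagonal blocks are $-2I$ at shared members, $-I$ at other members, and $0$ elsewhere. Let $M$ be the block matrix with rows indexed by sites and columns indexed by types, with $I$ in position $(x,u)$ for each member $x$ of $u$. For each overlap edge $uv$ with $d_u=8$, also put $P_{uv}$ in position $(x,v)$, where $x$ is the shared member of $u$. Define
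\[
B=A+MM^\T,
\]
and let $r$ be its order.

The off-diagonal entries of $B$ are nonnegative and form a connected graph. Every cycle of this graph uses an even number of irrational entries, because $\Gamma_0$ is bipartite and the ends of a marked path lie on the same side. Hence a diagonal matrix with entries $1$ and $\sqrt2$ conjugates $B$ to a rational matrix.

The matrix $A$ is the direct sum of the tails and a matrix $A_0$ that does not depend on the $q_u$. A tail with $\ell$ sites has the eigenvalues $2\cos(2\pi k/(2\ell+1))$ for $1\le k\le\ell$, so different tails share no eigenvalue. Since $M$ has rank $O(1)$, every eigenvalue of $B$ has multiplicity $O(1)$.

Choose one tail of each scalar type, and let $W$ be the set of last sites of these tails. Call an eigenvector of $B$ \emph{hidden} if it vanishes on $W$. Let $\chi\in\QQ[t]$ be the characteristic polynomial of $B$ on the span of the hidden eigenvectors.

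\begin{lemma}\label{lem:hidden}
Every root of $\chi$ is an eigenvalue of $A_0$ and is larger than $-10$. In particular $\deg\chi=O(1)$.
\end{lemma}

\begin{proof}
Let $\psi$ be a hidden eigenvector whose eigenvalue $\theta$ is not an eigenvalue of $A_0$. Put $\nu=M^\T\psi$, so that $(\theta-A)\psi=M\nu$. Working back along the chosen tail of a scalar type $u$, we find that $\psi$ vanishes on this tail and then that $\nu_u=0$.

Call a type \emph{resonant} if one of its tails has the eigenvalue $\theta$. At most one type is resonant. For any other type $u$, we can invert $\theta-A$ on all components of $A$ that meet column $u$ of $M$. This gives $\nu_u=\sum_vG_{uv}\nu_v$, where for $v\ne u$ the matrix $G_{uv}$ is zero unless $uv$ is an edge. For an edge, $G_{uv}$ has the same zero pattern as $P_{uv}$.

Applying this to $e_i$ and $f_i$ shows that in each gadget $(\nu_E,\nu_F)$ has at most one nonzero coordinate. If this coordinate lies in $\nu_E$, say, then some $e_i$ is resonant. So $F$ is not resonant, and $0=\nu_F=G_{FE}\nu_E\ne0$, a contradiction. Hence $\nu=0$. Now $\psi$ is an eigenvector of $A$ supported on one tail, and $\nu=0$ says that it vanishes at the first site. So $\psi=0$, which is absurd.

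The matrix $A_0$ has exactly one eigenvalue that is at most $-10$, namely the least eigenvalue of the component containing the star. It is simple, it exceeds $-12$, and its eigenvector is nonzero at the member of this component. Since $B=A+MM^\T$, an eigenvector of $B$ with this eigenvalue would have to be this eigenvector and also be killed by $M^\T$. That is impossible.
\end{proof}

\subsection*{Irreducibility}
We use the following result \cite[Corollary 1]{DZ07}. Let $\QQ^{\mathrm{ab}}$ be the field generated by all roots of unity, and let $\Phi\in\QQ^{\mathrm{ab}}[X,t]$. If $\Phi(X^n,t)$ is irreducible over $\QQ^{\mathrm{ab}}$ for every $n\ge1$, then $\Phi(\zeta,t)$ is irreducible over $\QQ^{\mathrm{ab}}$ for all but finitely many roots of unity $\zeta$.

Given distinct integers $j_w\ge2$ for $w\in W$, put $j=\max j_w$ and $k_w=2^{j-j_w}$. For a primitive $2^{j+1}$-th root of unity $\zeta$, define
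\[
B_\zeta=B+\sum_{w\in W}(\zeta^{k_w}+\zeta^{-k_w})\be_w\be_w^\T,\qquad
f(t)=\prod_{\operatorname{Im}\zeta>0}\frac{\det(t-B_\zeta)}{\chi(t)}\in\QQ[t].
\]
The product has $2^{j-1}$ factors.

\begin{lemma}\label{lem:irreducible}
The integers $j_w$ can be chosen so that $f$ is irreducible over $\QQ$.
\end{lemma}

\begin{proof}
Fix $\rho\in W$. We add the diagonal entries $2\cos(\pi/2^{j_w})$ one at a time, with increasing $j_w$, leaving $\rho$ for last.

Let $B'$ be the current matrix and $w\ne\rho$ the next site. We claim that for all but finitely many real $a$, every eigenvector of $B'+a\be_w\be_w^\T$ that vanishes at $\rho$ also vanishes at $w$. Such an eigenvector is then an eigenvector of $B'$. Indeed, suppose that an eigenvector vanishes at $\rho$ but not at $w$. Its eigenvalue is an eigenvalue of $B'$ or a zero of $\be_\rho^\T(t-B')^{-1}\be_w$. This rational function is nonzero by nonnegativity and connectivity, so there are finitely many possible eigenvalues. Each occurs for at most one $a$, since two such eigenvectors $\psi,\psi'$ for $a,a'$ satisfy $(a-a')\psi_w\psi'_w=0$. This proves the claim.

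We therefore reach a matrix $B'$ in which every eigenvector vanishing at $\rho$ is a hidden eigenvector of $B$. Write $\be_\rho^\T(t-B')^{-1}\be_\rho=h/g$ in lowest terms with $g$ monic. Then $g,h\in\QQ^{\mathrm{ab}}[t]$, and
\[
\det(t-B'-a\be_\rho\be_\rho^\T)=\chi\cdot(g-ah).
\]
The function $h/g$ is strictly decreasing between its poles, which are real and simple. So $g+2h$ and $g-2h$ are coprime and have simple roots, and $g^2-4h^2$ is not a square. Thus $U+U^{-1}=g/h$ defines a quadratic extension of $\CC(t)$. The function $U$ has a simple pole above $t=\infty$, so $X^n-U$ is irreducible over this extension. It follows that $\Phi(X^n,t)$ is irreducible for every $n$, where $\Phi=Xg-(X^2+1)h$.

By \cite{DZ07}, the polynomial $g-ah$ is irreducible over $\QQ^{\mathrm{ab}}$ for $a=2\cos(\pi/2^j)$ and all large $j$. Take $j_\rho=j$. The factors of $f$ are then the Galois conjugates of $g-ah$. The sum of the roots of $g-ah$ is $\sum_w2\cos(\pi/2^{j_w})$ plus a rational number. This sum generates $\QQ(a)$, because all terms but one lie in its unique maximal subfield. So the conjugates are distinct, and their product is irreducible over $\QQ$.
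\end{proof}

The algorithm of \cref{thm:reduction} searches for such integers $j_w$. It outputs
\[
\lambda=-(\text{the least root of }f),\qquad p=25r,\qquad\kappa=2^{j-1}r.
\]
Each $B_\zeta$ contains the star as a principal submatrix, so it has an eigenvalue that is at most $-10$. All its eigenvalues exceed $-12$. By \cref{lem:hidden}, we have $10\le\lambda\le12$, and $-\lambda$ is the least of all eigenvalues of the matrices $B_\zeta$.

\begin{proof}[Proof of \cref{thm:reduction}(a)]
By \cref{prop:system}, the system has a solution on some number $m$ of points. Repeat the definition of $B$ with $\RR^{d_um}$ and $\tP_{uv}$ in place of $\RR^{d_u}$ and $P_{uv}$. The resulting matrix $T_1$ is conjugate to $B\otimes I_m$, by applying $U_u$ at every site of type $u$.

By \cref{lem:realize}(i), the new $M$ is a $\{0,1\}$-matrix. The number of ones in each row is minus the corresponding diagonal entry of the new $A$, and two rows share at most one nonzero column. No edge of $A$ joins two members. Hence $T_1$ is a signed graph.

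Let $C$ be the signed cyclic shift on $2^j$ coordinates with $C^{2^j}=-I$. Let $I_w$ be the coordinate projection onto the site $w$, and put
\[
T=T_1\otimes I+\sum_{w\in W}I_w\otimes(C^{k_w}+C^{-k_w}).
\]
The new edges form disjoint cycles, each with one negative edge, so $T$ is a signed graph. Its spectrum is that of $\bigoplus_\zeta B_\zeta\otimes I_m$, summed over all $2^j$ primitive roots. So $T$ has order $2^jrm$, and its least eigenvalue $-\lambda$ has multiplicity at least $2m$.

It remains to color $T$. Changing the signs of all edges at a vertex preserves the spectrum. By doing so at connectors, we can give each $4$-cycle in \cref{lem:realize}(ii) exactly one negative edge. Every negative edge then lies in a new cycle, or in a component of $A$ that has at most $8$ vertices and is a tree or has this $4$-cycle as its only cycle. These components are induced subgraphs of $T$. Hence each component of the graph of negative edges has at most $8$ vertices and spans no positive edge. Contract these components. As $T$ has maximum degree at most $3r$, the contracted graph can be properly colored with $25r$ colors. Thus $k_p(\lambda)\le\kappa$.
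\end{proof}

\section{Recovering the structure from the eigenvalue}\label{sec:inverse}

We now prove \cref{thm:reduction}(b). We begin with a form of Hoffman's structure theorem~\cite{Hof73}; see \cite{CKLY26} for general signed graphs. We need the coloring to make $H$ nonnegative, so we include a proof.

\begin{lemma}\label{lem:hoffman}
There is an absolute constant $C_0$ with the following property. Let $T$ be a signed graph that is $p$-colorable for some $p$, and suppose that no principal submatrix of order at most $C_0$ has an eigenvalue below $-12$. Then $T=S+HH^\T$, where $H$ is a $\{0,1\}$-matrix with at most $12$ ones in each row, and each row of $S$ has $\ell^1$-norm at most $C_0$.
\end{lemma}

\begin{proof}
Let $k$ be a large constant, and take $C_0$ much larger. Any $C_0$ vertices can be regarded as vectors with Gram matrix $T+12I$. By a \emph{clique} we mean a set $K$ of $k$ vertices with all pairs positive. Let $\bar K$ be its mean, so $\norm{\bar K}^2=1+O(1/k)$.

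A vertex $v\notin K$ cannot have both $300$ positive neighbors and $300$ other vertices in $K$. Otherwise the difference $x$ of the two sums has $\norm x^2=22\cdot300$ and $\ang{v,x}\ge300$, which violates the Cauchy--Schwarz inequality. Let $K^*\supseteq K$ be the set of vertices that are positively joined to all but fewer than $300$ vertices of $K$. By colorability, each vertex has at most one negative edge to $K$. Hence
\begin{equation}\label{eq:member}
\ang{v,\bar K}=1_{K^*}(v)+O(1/k).
\end{equation}

Let $K_1,K_2$ be cliques. If $\abs{K_1\cap K_2^*}<300$, then $\ang{\bar K_1,\bar K_2}=O(1/k)$. Otherwise all but $300^2$ vertices of $K_2$ have $300$ positive neighbors in $K_1$, and so they lie in $K_1^*$. Then $\ang{\bar K_1,\bar K_2}=1+O(1/k)$, so $\bar K_1$ and $\bar K_2$ are close, and $K_1^*=K_2^*$ by \cref{eq:member}.

Call the distinct sets $K^*$ \emph{hubs}, and let $H$ be their incidence matrix. Different hubs have nearly orthonormal means. Since $\norm v^2=12$, \cref{eq:member} shows that each vertex lies in at most $12$ hubs.

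Suppose that row $v$ of $S=T-HH^\T$ has very many nonzero entries. By Ramsey's theorem there is a set $K\not\ni v$ of $k$ vertices $w$ with $S_{vw}\ne0$ such that $T$ is constant on the pairs in $K$, the entry $T_{vw}$ does not depend on $w$, and each hub containing $v$ contains all or none of $K$. The pairs in $K$ are not negative, by the eigenvalue bound.

Suppose that they are zero. If $T_{vw}\ne0$, then $v$ is adjacent to all of $K$. If $T_{vw}=0$, then $K$ lies in a hub, so by averaging some vertex is adjacent to at least $k-300$ vertices of $K$. In both cases a large induced star violates the eigenvalue bound.

So $K$ is a clique, and $K^*$ is the only hub containing it. Then $(HH^\T)_{vw}=1_{K^*}(v)=T_{vw}$ for $w\in K$, a contradiction.
\end{proof}

\subsection*{The spectrum}
Assume the hypothesis of \cref{thm:reduction}(b). Fix algebraically independent numbers $\gamma_u\in(1,2)$, and take $q_u=\lfloor\gamma_uq\rfloor$ with $q\to\infty$. For each $q$, choose a graph $T$ from the corresponding sequence whose order $n$ is large in terms of $q$ and the degree bound. Implicit constants do not depend on $q$.

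Consider the sets of at most $C_0$ vertices that span an eigenvalue below $-12$. At most $p$ of them can be pairwise disjoint and nonadjacent. Deleting a maximal such family together with its neighbors removes a negligible number of vertices. So we may assume that \cref{lem:hoffman} applies to $T$.

Let $m_0$ be the multiplicity of $-\lambda$, and put $m=2^{j-1}m_0$. Then $n\le(r+1)m$. The characteristic polynomial of $T$ is divisible by $f^{m_0}$, which has degree $(r-O(1))m$. So $T$ has only $O(m)$ further eigenvalues. Their sum is $O(m)$, because $T$ and $B$ have trace zero. All but $p$ of them are at least $-12$, and those $p$ are bounded by the maximum degree. Hence their absolute values sum to $O(m)$.

By Weyl's inequality, each $B_\zeta$ has $d_u$ eigenvalues equal to $q_u+O(1)$ for each type $u$. Its other eigenvalues are bounded, and all but $O(1)$ of them lie in $(-2,2)$. We conclude the following.
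\begin{enumerate}[(S1)]
\item Only $O(m)$ eigenvalues of $T$ lie outside $(-2,2)$, and every eigenvalue has multiplicity $O(m)$.
\item For each type $u$, there are $d_um$ eigenvalues of $T$ equal to $q_u+O(1)$. The remaining eigenvalues outside $(-2,2)$ have absolute values summing to $O(m)$.
\item For a scalar type $u$, let $\theta_u$ be the eigenvalue of $B$ near $q_u$. Then $T$ has $m$ eigenvalues equal to $\theta_u+O(q^{-L})$.
\end{enumerate}
For (S3), note that the unit eigenvector of $B$ for $\theta_u$ decays by a factor of order $q$ at each step along a tail. It is therefore $O(q^{-L})$ on $W$, so it is an approximate eigenvector of every $B_\zeta$.

\subsection*{The hubs}
Write $T=S+HH^\T$ as in \cref{lem:hoffman}. Let $C_1=2C_0+4$, and move the contribution of each hub with fewer than $C_1$ vertices into $S$. The rows of $S$ remain bounded. Let $D$ be the diagonal matrix of the sizes of the remaining hubs, and let $s$ be their number.

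The matrix $D^{-1/2}H^\T HD^{-1/2}$ has unit diagonal and norm at most $12$, so at least $s/24$ of its eigenvalues are at least $1/2$. Since $T\succeq HH^\T-C_0I$, the matrix $T$ has at least $s/24$ eigenvalues that are at least $C_1/2-C_0=2$. Hence $s=O(m)$, and so $S$ also satisfies (S1).

The entry $S_{vv}$ is minus the number of hubs containing $v$. We use the following consequence of the classification of McKee and Smyth~\cite{MS07}. Suppose that a connected symmetric integer matrix of order at least $9$ has a nonzero diagonal entry and has all its eigenvalues in $(-2,2)$. Then it is a path with edge weights $\pm1$, and its nonzero diagonal entries are $\pm1$ and occur only at the ends.

Consider the ball of radius $L+5$ around a vertex in the graph of $S$. Call the vertex \emph{bad} if this ball is a whole component or spans an eigenvalue outside $(-2,2)$. There are only $O(m)$ bad vertices. Otherwise, since the degrees are bounded, we would find too many pairwise nonadjacent balls of the same isomorphism type, contradicting (S1) for $S$. If a vertex $v$ in a hub is not bad, then it lies in exactly one hub, and up to distance $L$ the matrix $S$ looks from $v$ like a tail, apart from signs.

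Let $\phi_k$ be the first diagonal entry of the $k$-th power of an infinite tail, and put $\phi(t)=\sum_{k\ge0}\phi_kt^{-k-1}$. The $\phi_k$ are integers and $\phi_0=1$. Write $\norm\cdot_1$ for the sum of the absolute values of the entries. We have shown that
\begin{equation}\label{eq:sparse}
\norm{H^\T S^kH-\phi_kD}_1=O(m)\qquad\text{for }0\le k\le L.
\end{equation}
The top $s$ eigenvalues of $T$ are within $O(1)$ of those of $H^\T H$. By \cref{eq:sparse} with $k=0$ and Lidskii's inequality, the latter are at $\ell^1$-distance $O(m)$ from the hub sizes. By (S2), we can therefore give $d_um$ hubs the label $u$ for each type $u$, and give all other hubs the label $*$, so that $\norm{D-Q}_1=O(m)$. Here $Q$ is diagonal, with entry $q_u$ at hubs labeled $u$ and entry $0$ at hubs labeled $*$.

Put $\epsilon=1/t$, and define symmetric integer matrices $Z_k$ by
\[
\frac{H^\T(t-S)^{-1}H}{\phi(t)}=Q+Z,\qquad Z=\sum_{k\ge0}Z_k\epsilon^k.
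\]
Then $\norm{Z_k}_1=O(m)$ for $k\le L$. Also $Z_0=H^\T H-Q$ is nonnegative off the diagonal.

Define $Z^\circ$ in the same way from $M$ and $A$. Its coefficients up to order $L$ do not depend on $q$. For distinct types $u,v$, the block $Z^\circ_{uv}$ is zero unless $uv$ is an edge. For an edge,
\[
Z^\circ_{uv}=\epsilon^{o_{uv}}(P_{uv}+O(\epsilon)),
\]
where $o_{uv}=0$ for an overlap edge and $o_{uv}=3$ for an ordinary edge.

We next discard a few hubs, using the standard subsequence splitting argument. Let $\omega(K)$ be the total $\ell^1$-norm of row $K$ in $Z_0,\dots,Z_L$. Pass to a subsequence along which
\[
\delta(b)=\lim_{q\to\infty}\frac1m\sum_{\omega(K)>b}\omega(K)
\]
exists for each integer $b$. Let $b_q\le\log q$ tend to infinity so slowly that $\frac1m\sum_{\omega(K)>b_q}\omega(K)\to\inf_b\delta(b)$. Discard the $o(m)$ hubs with $\omega(K)>b_q$, and restrict all matrices to the hubs that remain. These satisfy $\omega\le\log q$ and
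\begin{equation}\label{eq:ui}
\lim_{b\to\infty}\limsup_{q\to\infty}\frac1m\sum_{\omega(K)>b}\omega(K)=0.
\end{equation}

Call two hubs adjacent if some $Z_k$ with $k\le L$ has a nonzero entry between them. By \cref{eq:ui}, every set of $o(m)$ hubs has $o(m)$ neighbors. Also, for each $\eta>0$, all but $\eta m$ hubs have only hubs with $\omega=O_\eta(1)$ within distance $4L$.

We say \emph{almost all} for all but $o(m)$, and we write $Y\approx Y'$ if almost all rows of $Y$ and $Y'$ agree. For matrices built from blocks of $Z_0,\dots,Z_L$ by boundedly many sums, products and transposes, these operations preserve the relation $\approx$. Moreover, $YY^\T\approx0$ implies $Y\approx0$.

\subsection*{Reading the perturbation series}
First eliminate the label $*$. For types $u$ and $v$, let
\[
Z'_{uv}=Z_{uv}+Z_{u*}\bigl(\phi^{-1}-Z_{**}\bigr)^{-1}Z_{*v},
\]
expanded as a power series in $\epsilon$. It has integer coefficients and the same constant term as $Z_{uv}$. For a scalar type $u$, and indeterminates $x_v$ indexed by the other types, put
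\[
\Sigma_u=Z'_{uu}+\sum_{k\ge1}\ \sum_{v_1,\dots,v_k\ne u}x_{v_1}\cdots x_{v_k}\,Z'_{uv_1}Z'_{v_1v_2}\cdots Z'_{v_ku}.
\]
Define the scalar series $\Sigma_u^\circ$ in the same way from $Z^\circ$.

\begin{lemma}\label{lem:read}
For each monomial in $\epsilon$ and the $x_v$ of total degree less than $L$, its coefficients in $\Sigma_u$ and in $\Sigma_u^\circ I$ agree in almost all rows.
\end{lemma}

\begin{proof}
Let $\theta=\theta_u$. In the span of the eigenvectors given by (S3), consider the vectors $\psi$ for which $\nu=H^\T\psi$ vanishes on the discarded hubs. They form a space of dimension $m-o(m)$. For such $\psi$, the quantity $\norm\nu^2=\psi^\T(T-S)\psi$ has order $q\norm\psi^2$, and
\[
\norm{(\theta-S)\psi-H\nu}=O(q^{-L})\norm\psi.
\]
The remaining columns of $H$ form a matrix of norm $O(\sqrt q)$. Multiplying by $H^\T(\theta-S)^{-1}/\phi(\theta)$ gives
\[
\norm{\bigl(\phi(\theta)^{-1}-Q-Z\bigr)\nu}=O(q^{-L})\norm\nu\qquad\text{at }\epsilon=1/\theta.
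\]

We have $\norm{Z_k}\le O(1)^{k+1}q$ for all $k$, so the terms of $Z$ with $k>L$ contribute $O(q^{-L})$. The other terms have norm $O(\log q)$. Also $\phi(\theta)^{-1}=\theta+O(1)$, so outside the block $u$ the diagonal entries of $\phi(\theta)^{-1}-Q$ have order $q$. We can therefore solve for the other blocks of $\nu$ in terms of $\nu_u$ by a Neumann series. We obtain $\norm{\nu_u}=(1-o(1))\norm\nu$ and
\[
\norm{\bigl(\phi(\theta)^{-1}-q_u-\Sigma_u^{<L}\bigr)\nu_u}\le q^{-L+o(1)}\norm{\nu_u}.
\]
Here the superscript means that we keep the terms of total degree less than $L$ and evaluate at
\[
\epsilon=1/\theta,\qquad x_v=\bigl(\phi(\theta)^{-1}-q_v\bigr)^{-1}.
\]
The same computation for $B$ gives $\phi(\theta)^{-1}-q_u=(\Sigma_u^\circ)^{<L}+O(q^{-L})$. Hence almost all singular values of $\Xi=\Sigma_u^{<L}-(\Sigma_u^\circ)^{<L}I$ are at most $q^{-L+o(1)}$.

Suppose that, along a subsequence, $\Omega(m)$ rows of $\Xi$ are nonzero before evaluation. By \cref{eq:ui}, we can choose $\Omega(m)$ of them that are pairwise at distance more than $2L$ and have only hubs with bounded $\omega$ within distance $2L$. These rows have disjoint supports. Their entries come from a fixed finite set of polynomials with algebraic coefficients and degree less than $L$.

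Now $q\epsilon\to1/\gamma_u$ and $qx_v\to1/(\gamma_u-\gamma_v)$, and these limits are algebraically independent. So the lowest homogeneous part of a nonzero entry does not vanish at the limit point, and the entry has absolute value $\Omega(q^{1-L})$. Thus $\Xi$ has $\Omega(m)$ singular values of size $\Omega(q^{1-L})$, a contradiction.
\end{proof}

\begin{proof}[Proof of \cref{thm:reduction}(b)]
By \cref{prop:system}, it suffices to produce an approximate solution of the involution system. For an edge $uv$ of $\Gamma$, let $\hP_{uv}$ be the coefficient of $\epsilon^{o_{uv}}$ in $Z'_{uv}$. This is an integer matrix, and it is nonnegative if $uv$ is an overlap edge. We apply \cref{lem:read} to several monomials.

\smallskip
\emph{Nonedges.} The coefficient of $x_v$ in $\Sigma_u$ is $Z'_{uv}(Z'_{uv})^\T$. So if $u$ is scalar and $v\ne u$ is not adjacent to $u$, then $Z'_{uv}\approx0$ modulo $\epsilon^{50}$. Below we work only with orders at most $21$ in $\epsilon$, and only with sets of types in which every nonadjacent pair contains a scalar type. So nonedges never contribute.

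\smallskip
\emph{Paths.} Let $v_0,\dots,v_k$ be a single edge or an induced path in a gadget, with $v_0$ scalar. Only one walk contributes to the coefficient of $x_{v_1}^2\cdots x_{v_{k-1}}^2x_{v_k}$ in $\Sigma_{v_0}$, namely the walk to $v_k$ and back. This coefficient is therefore $\mathcal Z\mathcal Z^\T$, where $\mathcal Z=Z'_{v_0v_1}\cdots Z'_{v_{k-1}v_k}$. So in almost all rows $\mathcal Z$ vanishes to the same order as its counterpart for $Z^\circ$, and we know the Gram matrix of its leading coefficient.

In particular, for an edge $uv$ with $u$ scalar, $Z'_{uv}\approx0$ modulo $\epsilon^{o_{uv}}$. If both ends are scalar, then $\hP_{uv}\hP_{uv}^\T\approx P_{uv}^2I$ and $\hP_{uv}^\T\hP_{uv}\approx P_{uv}^2I$.

In a gadget, write $Y_i=\hP_{e_iE}$, $Y'_i=\hP_{f_iF}$ and $\Lambda=\hP_{EF}$. Let $Y$ and $Y'$ be the matrices obtained by stacking the $Y_i$ and the $Y'_i$. The paths $e_i,E$ and $e_i,E,e_k$ give $YY^\T\approx2I$. So, after removing $o(m)$ rows, $Y^\T Y/2$ is an orthogonal projection of order at most $8m$ and trace $8m-o(m)$, with diagonal entries in $\{0,\frac12,1\}$. Hence $Y^\T Y\approx2I$. Similarly $Y'Y'^\T\approx2I$ and $Y'^\T Y'\approx2I$.

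The paths $e_i,E,F$ now show that $Z'_{EF}\approx0$ modulo $\epsilon^3$. These paths, the paths $e_i,E,F,f_k$ and the reverses of the latter give
\begin{equation}\label{eq:gadget}
(Y_i\Lambda)(Y_i\Lambda)^\T\approx8I,\qquad
\Lambda_{ik}\Lambda_{ik}^\T\approx4(P_{EF})_{ik}^2I,\qquad
\Lambda_{ik}^\T\Lambda_{ik}\approx4(P_{EF})_{ik}^2I,
\end{equation}
where $\Lambda_{ik}=Y_i\Lambda Y_k'^\T$.

\smallskip
\emph{Cycles.} From now on we identify $\Gamma_0$ with its first copy. Consider the induced cycles $0,g,R,h$ for distinct symbols $g,h\in R$, and the induced cycles $a,b,c,f_1,F,E,e_1$ for marked paths $a,b,c$. Let $u$ be the first vertex of such a cycle, and take the product of the $x_v$ over its other vertices. Only the two orientations of the cycle contribute to this monomial in $\Sigma_u$.

Let $\mathcal O$ be the product of the matrices $\hP$ around the cycle, divided by the product of the weights $P$. Then $\mathcal O+\mathcal O^\T\approx2I$, and we know that $\mathcal O\mathcal O^\T\approx I$. Hence $(\mathcal O-I)(\mathcal O-I)^\T\approx0$, and so $\mathcal O\approx I$. For the two kinds of cycles this says that
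\begin{equation}\label{eq:cycles}
\hP_{0g}\hP_{gR}\approx\hP_{0h}\hP_{hR},\qquad
\Lambda_{11}\approx2\,\hP_{e_1a}\hP_{ab}\hP_{bc}\hP_{cf_1}.
\end{equation}

\smallskip
\emph{Marked paths.} We claim that for a marked path $a,b,c$, almost every row and column of $\hP_{ab}\hP_{bc}$ has four entries $\pm1$. Almost all rows and columns have squared norm $4$, so it suffices to show that almost every row has an odd entry.

Almost all rows of $Y_5,\dots,Y_8$ are nonnegative, have squared norm $2$, and are mutually orthogonal. They are therefore indicator vectors of disjoint pairs, and these pairs cover almost all hubs labeled $E$. The same holds for $Y'_5,\dots,Y'_8$.

A typical row $y$ of $Y_1$ has squared norm $2$ and is orthogonal to all these pairs. So $y\equiv y^+\pmod2$ for one of the pairs $y^+$. By \cref{eq:gadget}, the vector $y^+\Lambda$ has squared norm $8$, and it has nonzero inner product with some row of each of $Y'_5,\dots,Y'_8$. It thus has at least four nonzero entries, and they cannot all be even. Hence $y\Lambda$ has an odd entry.

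On the other hand, $\Lambda_{1k}\approx0$ for $k\ne1$, so \cref{eq:cycles} gives
\[
Y_1\Lambda\approx\tfrac12Y_1\Lambda Y'^\T Y'\approx\tfrac12\Lambda_{11}Y'_1\approx\hP_{e_1a}\,(\hP_{ab}\hP_{bc})\,\hP_{cf_1}Y'_1.
\]
Since $\hP_{e_1a}$ agrees with a signed permutation matrix in almost all rows, the claim follows.

\smallskip
\emph{The involutions.} Let $X$ be the set of hubs labeled $0$. For a symbol $g$, almost every row and column of $\hP_{0g}$ has two entries $\pm1$, and almost all rows are mutually orthogonal. So almost all rows come in pairs with the same support. This pairing defines an involution $g$ of almost all of $X$, which we extend by the identity. Up to sign, almost all columns of $\hP_{0g}$ are the vectors $\be_x\pm\be_{gx}$.

Let $R$ be a block and $g\in R$. A typical column of $\hP_{0g}\hP_{gR}$ is a signed sum of two such vectors, and it has four nonzero entries. Its support is therefore a $g$-invariant $4$-set. By \cref{eq:cycles} this support does not depend on $g\in R$, and these supports cover almost all of $X$.

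Finally, let $\{g,h\}$ be a conflict. Each typical $x$ with $gx=hx$ produces an entry $\pm2$ in $\hP_{g0}\hP_{0h}$. By the claim, there are only $o(m)$ such points. We have thus found an approximate solution.
\end{proof}

\section{Further remarks}

\cref{thm:main} concerns all pairs of angles together, and it does not prevent the solution of particular cases. In our instances $\lambda$ is bounded, but both $p$ and the degree of $\lambda$ are very large. We use large $p$ to accommodate the large cliques. For $p\le2$ the limit is computable by \cite[Theorem 1.12]{JTYZZ23}.

\begin{question}
Is there a fixed $p$ for which $1/k_p(\lambda)$ is not computable? Is this already so for $p=3$?
\end{question}

The proof relies on the Galois conjugates of $\lambda$, so it says nothing about rational angles.

\begin{question}
Can $\limsup N_{\alpha,\beta}(d)/d$ be approximated by an algorithm when $\alpha$ and $\beta$ are rational?
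\end{question}

We have shown that no single algorithm works for all inputs. A stronger conclusion may hold.

\begin{question}
Is there one pair of algebraic numbers $\alpha,\beta$ for which $\limsup N_{\alpha,\beta}(d)/d$ is not a computable real number?
\end{question}

\begin{thebibliography}{99}

\bibitem{BB24} I. Balla and M. Buci\'c, \emph{Equiangular lines via improved eigenvalue multiplicity}, arXiv:2409.16219.

\bibitem{BDKS18} I. Balla, F. Dr\"axler, P. Keevash, and B. Sudakov, \emph{Equiangular lines and spherical codes in Euclidean space}, Invent. Math. \textbf{211} (2018), 179--212.

\bibitem{BL06} Y. Bilu and N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica \textbf{26} (2006), 495--519.

\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick, \emph{The Aldous--Lyons conjecture I: Subgroup tests}, arXiv:2408.00110.

\bibitem{BCV} L. Bowen, M. Chapman, and T. Vidick, \emph{The Aldous--Lyons conjecture II: Undecidability}, arXiv:2501.00173.

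\bibitem{Bukh16} B. Bukh, \emph{Bounds on equiangular lines and on related spherical codes}, SIAM J. Discrete Math. \textbf{30} (2016), 549--554.

\bibitem{CKLY26} M.-Y. Cao, J. H. Koolen, J.-Y. Liu, and Q. Yang, \emph{A structure theory for signed graphs with fixed smallest eigenvalue}, arXiv:2602.20783.

\bibitem{DGS77} P. Delsarte, J.-M. Goethals, and J. J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{DZ07} R. Dvornicich and U. Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007), 527--554.

\bibitem{HN11} H. Hatami and S. Norine, \emph{Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. \textbf{24} (2011), 547--565.

\bibitem{Hof73} A. J. Hoffman, \emph{On spectrally bounded graphs}, in: A Survey of Combinatorial Theory, North-Holland, 1973, 277--283.

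\bibitem{JP20} Z. Jiang and A. Polyanskii, \emph{Forbidden subgraphs for graphs of bounded spectral radius, with applications to equiangular lines}, Israel J. Math. \textbf{236} (2020), 393--421.

\bibitem{JP21} Z. Jiang and A. Polyanskii, \emph{Forbidden induced subgraphs for graphs and signed graphs with eigenvalues bounded from below}, arXiv:2111.10366.

\bibitem{JTYZZ21} Z. Jiang, J. Tidor, Y. Yao, S. Zhang, and Y. Zhao, \emph{Equiangular lines with a fixed angle}, Ann. of Math. (2) \textbf{194} (2021), 729--743.

\bibitem{JTYZZ23} Z. Jiang, J. Tidor, Y. Yao, S. Zhang, and Y. Zhao, \emph{Spherical two-distance sets and eigenvalues of signed graphs}, Combinatorica \textbf{43} (2023), 203--232.

\bibitem{KK24} I. Koval and M. Kwan, \emph{Exponentially many graphs are determined by their spectrum}, Q. J. Math. \textbf{75} (2024), 869--899.

\bibitem{LS73} P. W. H. Lemmens and J. J. Seidel, \emph{Equiangular lines}, J. Algebra \textbf{24} (1973), 494--512.

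\bibitem{LL26} H. Li and X. Liu, \emph{Turing universality, computability, and incompleteness in hypergraph Tur\'an theory}, arXiv:2609.04295.

\bibitem{MS07} J. McKee and C. Smyth, \emph{Integer symmetric matrices having all their eigenvalues in the interval $[-2,2]$}, J. Algebra \textbf{317} (2007), 260--290.

\bibitem{Mer90} N. D. Mermin, \emph{Simple unified form for the major no-hidden-variables theorems}, Phys. Rev. Lett. \textbf{65} (1990), 3373--3376.

\bibitem{Slo19} W. Slofstra, \emph{The set of quantum correlations is not closed}, Forum Math. Pi \textbf{7} (2019), e1.

\end{thebibliography}

\end{document}
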